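# The parabolic Anderson model on Dirichlet spaces of dimension less than four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We renormalise the parabolic Anderson model with spatial white noise for every conservative symmetric Markov semigroup on a finite measure space whose kernel is $O(t^{-\nu/2})$ with $\nu<4$. We do the same on unbounded strongly local spaces, under a volume growth condition. No regularity of the heat kernel and no renormalisation hypothesis is needed. In finite measure, the bound on the dimension is necessary for convergence in a Hölder topology. On non-collapsed $3$-manifolds with Ricci curvature bounded below, the solution is global exactly when the volume growth is subexponential.

## 1. Introduction

Since the appearance of regularity structures [H] and paracontrolled calculus [GIP], the parabolic Anderson model (PAM)
$$(\partial_t+L)u=u\,\xi \tag{1.1}$$
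has been a standard test for methods in singular stochastic PDEs. Here $\xi$ is a time-independent white noise on a measure space $(M,\mu)$. In dimension three, $\xi$ has regularity just below $-3/2$ and $u$ just below $1/2$, so their product has no classical meaning. One replaces $\xi$ by a regularisation $\xi^\varepsilon$, subtracts a deterministic function $c^\varepsilon$, and asks whether the solutions of
$$(\partial_t+L)u^\varepsilon=u^\varepsilon(\xi^\varepsilon-c^\varepsilon),\qquad u^\varepsilon(0)=u_0 \tag{1.2}$$
converge.

The usual answer has a probabilistic half, the convergence of finitely many polynomial functionals of the noise, and an analytic half, which builds $u$ from them. Hairer and Labbé [HL2] completed both on $\mathbb R^3$. Bailleul, Bernicot and Frey [BBF] carried out the analytic half on possibly unbounded $3$-manifolds, for $L=-\sum V_i^2$ with Gaussian bounds on the heat kernel and its iterated derivatives. Their main theorem gives the convergence of $u^\varepsilon$ in weighted parabolic Hölder spaces. It is conditional on their Assumption (B), which postulates the probabilistic half.

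We prove an unconditional result in which the only quantitative hypothesis on the heat kernel is
$$\|P_t\|_{1\to\infty}\le C\,t^{-\nu/2}\qquad(0<t\le1),\qquad P_t:=e^{-tL}, \tag{1.3}$$
for some $0<\nu<4$. Our Assumption **(A)**, stated in Section 3.1, asks that $P_t$ be a conservative symmetric Markov semigroup satisfying (1.3). It also asks that either $\mu$ be finite, or $L$ be local on a metric space with at most exponential volume growth.

A *domain* is $M$ in the first case and a bounded open set in the second, and $L_D$ is the operator with Dirichlet condition outside $D$. *Regularisations* are also defined in Section 3.1; the main example is $\xi^\varepsilon=P_\varepsilon\xi$.

**Theorem 1.** *Assume **(A)**. For each regularisation there are deterministic bounded functions $c^\varepsilon$ with the following properties. For every domain $D$ there is a random self-adjoint operator $H_D$ with compact resolvent, independent of the regularisation, such that for all $T<\infty$ and $q\in[1,\infty]$,*
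$$\sup_{0\le t\le T}\big\|e^{-t(L_D-\xi^\varepsilon+c^\varepsilon)}-e^{-tH_D}\big\|_{q\to q}\longrightarrow0\quad\text{in probability.}$$
*Moreover,*
$$\mathbb P\big(\inf\operatorname{spec}H_D<-\lambda\big)\le C_D\,e^{-c\lambda^{2-\nu/2}}\qquad(\lambda\ge 0),$$
*and $H_D(\xi+\psi)=H_D(\xi)-\psi$ almost surely for each $\psi\in L^2\cap L^\infty$. The functions $c^\varepsilon$ are invariant under every symmetry of $\mu$, $L$ and the regularisation.*

Fix $o\in M$ and $\ell\ge0$. Set $B_R=B(o,R)$, $\langle x\rangle=1+d(o,x)$ and $w_t(x)=e^{(\ell+t)\langle x\rangle}$. On $[0,T]\times M$ we use the parabolic Hölder norm
$$\|u\|_{\alpha,w}=\sup_t\Big\|\frac{u(t)}{w_t}\Big\|_\infty+\sup_{t,\;0<s\le1}s^{-\alpha/2}\left(\Big\|\frac{u(t)-P_su(t)}{w_t}\Big\|_\infty+\Big\|\frac{u(t+s)-u(t)}{w_{t+s}}\Big\|_\infty\right),$$
where $t+s\le T$ in the last term.

**Theorem 2.** *Assume **(A)** and $|u_0|\le Cw_0$. Let $u^\varepsilon$ be the Feynman–Kac solution of (1.2), with $c^\varepsilon$ as in Theorem 1.*

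*(a) If $\log\mu(B_R)=o(R^{4-\nu})$, then $u^\varepsilon$ converges in probability in $L^\infty([0,T]\times B_R)$ for all $T$ and $R$. If $\log\mu(B_R)=O(R^{4-\nu})$, the same holds for some deterministic $T>0$.*

*(b) Suppose $\mu(B_R)$ grows at most polynomially. Let $0<\alpha<\alpha'<2-\nu/2$, and suppose $|u_0-P_su_0|\le Cs^{\alpha'/2}w_0$ for $s\le1$. Then $u^\varepsilon$ converges in probability for $\|\cdot\|_{\alpha,w}$, for every $T$.*

For $\nu=3$, part (b) contains the convergence statement of [BBF, Theorem 1], without Assumption (B) and for rougher initial data; see Section 3.1. The two theorems also cover:

- symmetric uniformly elliptic operators $-\operatorname{div}(a\nabla)$ on $\mathbb R^3$ with merely measurable $a$;
- compact fractals satisfying (1.3) with $\nu<4$;
- the operators $(-\Delta)^s$, $0<s\le1$, on closed manifolds of dimension less than $4s$.

The restrictions on dimension and growth cannot be removed.

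**Theorem 3.** *Let $u_0=1$ and $\xi^\varepsilon=P_\varepsilon\xi$.*

*(a) Let $\mu$ be finite, and let $P_t$ be a conservative symmetric Markov semigroup mapping $L^2$ into $L^\infty$ for $t>0$. Let $c^\varepsilon$ be arbitrary deterministic bounded functions. Suppose that for some $a\in(0,1)$ the variables $\sup_{t\le1}t^{-a}\|u^\varepsilon(t)-1\|_\infty$ are tight along a sequence $\varepsilon\to0$. Then (1.3) holds with $\nu=4(1-a)$. For the Laplacian of a closed manifold of dimension at least four, $u^\varepsilon$ does not converge in law in $C([0,1]\times M)$ along any sequence $\varepsilon\to0$.*

*(b) Let $M$ be a complete connected Riemannian $3$-manifold with Ricci curvature bounded below and $\inf_x\mu(B(x,1))>0$. Let $L=-\Delta$, and take $c^\varepsilon$ from Theorem 1. If $\limsup R^{-1}\log\mu(B_R)>0$, there is a deterministic $T^*<\infty$ such that $\inf_{B_1}u^\varepsilon(t)\to\infty$ in probability for every $t>T^*$.*

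So in the setting of (a), let $\nu_*$ be the infimum of the exponents allowed in (1.3). The equation can be renormalised in a time-Hölder topology if and only if $\nu_*<4$, and the supremum of the Hölder exponents is then $1-\nu_*/4$. On the manifolds of (b), the solution always exists for a deterministic positive time, and it is global if and only if the growth is subexponential. On hyperbolic $3$-space the $c^\varepsilon$ are constants, and the solution explodes in finite time.

Let us compare with earlier work. Surfaces were treated in [BB, DDD, BDM], and Hölder coefficients in dimension two in [HT]. On Euclidean boxes of dimension at most three, the operator and the tail exponent in Theorem 1 are due to Labbé [La]. Matsuda and van Zuijlen [MZ] treat general subcritical potentials on Euclidean domains. Hairer and Singh [HS] develop regularity structures on manifolds, and Broux, Singh and Steele [BSS] prove the convergence of renormalised models with variable coefficients. Ferdinand, Mackowiak and Minguella [FMM] cover the full subcritical regime for fractional Laplacians in flat space and for the harmonic oscillator, with constant counterterms.

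On rough spaces, [CY] treats Wick-renormalised stochastic quantisation. Dimension four at vanishing coupling is studied in [GR, DS], and regular potentials on hyperbolic space in [GWX]. To our knowledge, all earlier constructions of the renormalised model use some regularity of the coefficients or of the heat kernel.

Our counterterms are defined by a recursion and not by a closed formula. We do not show that they can be taken constant on inhomogeneous manifolds. We bypass Assumption (B) of [BBF] and do not verify it, and we do not treat their Burgers system.

**Notations.** We set
$$\kappa:=1-\nu/4\in(0,1),\qquad \lambda_n:=2^n\quad(n\ge0).$$
For a kernel $K$, $\|K\|_{p,2}$ is the $L^p(\mu(dx))$ norm of $\|K(x,\cdot)\|_2$. Thus $\|K\|_{2,2}$ is the Hilbert–Schmidt norm and $\|K\|_{\infty,2}=\|K\|_{2\to\infty}$. Pointwise statements hold almost everywhere. Constants $C,c$ are deterministic and never depend on $\varepsilon$ or $n$.

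## 2. The argument in a nutshell

Suppose that $h=\lambda(L-V+\lambda)^{-1}1$ stays between $1/2$ and $2$. Conjugation by $h$ then turns $L-V$ into a Markov generator comparable to $L$, plus a potential of size $\lambda$. The Green function of $L-V+\lambda$ therefore has $L^2$ norm $O(\lambda^{-\kappa})$, however rough $V$ is. Up to bounded factors, this Green function is the derivative of $h(x)$ with respect to $V$. Gaussian concentration now says that $h$ fluctuates by only $O(\lambda^{-\kappa})$.

This reasoning is circular, since it starts from a bound on $h$. We break the circle by adding to the equation for $h$ a monotone barrier that confines $h$ to $(1/2,2)$. The barrier can only decrease the Green function, so concentration holds unconditionally. Counterterms remove the mean one scale at a time. As a result $h$ is close to $1$ with high probability, and the barrier is then inactive.

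Several ideas are borrowed. Conjugation by a positive function is the device of [HL1, MZ, MO]. Construction scale by scale goes back in this subject to Kupiainen [K] and Duch [Du]. Controlling a renormalised object by its mean and its Malliavin derivative is the strategy of [LOTT], with antecedents in homogenisation [GO]. Here that strategy is applied to the solution itself, with no expansion in the noise.

## 3. Geometric and functional settings

### 3.1. Framework

**Assumption (A).** *$(M,\mu)$ is a $\sigma$-finite standard Borel space. $P_t=e^{-tL}$ is a strongly continuous symmetric Markov semigroup on $L^2(\mu)$, with $P_t1=1$ and Dirichlet form $(\mathcal E,\mathcal F)$. The bound (1.3) holds with $0<\nu<4$, and so does one of the following.*

- ***(A1)** $\mu(M)<\infty$. We then set $d\equiv0$, so that every ball is $M$ and exit times are infinite.*
- ***(A2)** $(M,d)$ is a metric space with compact closed balls, and $\mathcal E$ is regular and strongly local. Compactly supported $1$-Lipschitz functions $f$ belong to $\mathcal F$, with energy measure $\Gamma(f)\le C\mu$. Also $\mu(B(x,r))\le Ce^{Cr}$ for all $x,r$.*

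We refer to [FOT] for Dirichlet forms. We write $p_t$ for the kernel of $P_t$ and $\mathcal F_D$ for the form domain of $L_D$.

Two facts from [CKS, Theorems 2.1 and 3.25] will be used. First, for a symmetric sub-Markovian semigroup, (1.3) is quantitatively equivalent to the Nash inequality
$$\|f\|_2^{2+4/\nu}\le C\big(\mathcal E(f)+\|f\|_2^2\big)\|f\|_1^{4/\nu}. \tag{3.1}$$
Second, under (A2), Davies' method gives
$$p_t(x,y)\le Ct^{-\nu/2}e^{Ct-c\,d(x,y)^2/t}\qquad(t>0), \tag{3.2}$$
with constants depending only on $\nu$ and on the constants in (3.1) and in the bound on $\Gamma(f)$.

A *regularisation* is a family $\xi^\varepsilon=A_\varepsilon\xi$, where the $A_\varepsilon$ are self-adjoint contractions of $L^2$ mapping $L^2$ into $L^\infty$, such that
$$\lim_{\varepsilon\to0}\|(1-A_\varepsilon)(1+L)^{-1/2}\|_{2\to2}=0,\qquad \sup_x\mathbb E\|\xi^\varepsilon\|_{L^\infty(B(x,1))}<\infty\ \text{ for each }\varepsilon .$$
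The choice $A_\varepsilon=P_\varepsilon$ qualifies. The first condition follows from the spectral theorem, and the second from $\xi^\varepsilon=P_{\varepsilon/2}\xi^{\varepsilon/2}$ and the kernel bounds.

The setting of [BBF, Theorem 1] satisfies (A2) with $\nu=3$. There the $V_i$ are divergence-free, so $L$ is associated with the strongly local form $\sum\|V_if\|_2^2$. The assumed Gaussian and Lipschitz kernel bounds make the semigroup Feller, so the form is regular. With Ahlfors regularity they give (1.3), polynomial volume growth, and $\int d(x,y)^2p_t(x,y)\mu(dy)\le Ct$, which yields the bound on $\Gamma(f)$.

The Lipschitz kernel bound, applied to $f=P_1f+\sum_j(P_{2^{-j-1}}-P_{2^{-j}})f$, shows that $\|\cdot\|_{\alpha,w}$ controls the parabolic Hölder norm of [BBF]. Their weights correspond to $\ell=0$ or $1$. Their initial data, in $C^{4\alpha}_{w_0}$, satisfy our hypothesis for every $\alpha'<1/2$.

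### 3.2. Ground state transforms

We call $h$ *admissible* if $1/2\le h\le2$ and $Lh\in L^\infty$, meaning that $h\in(1+L)^{-1}L^\infty$. Set
$$\mathcal E^h(f):=\lim_{t\to0}\frac1{2t}\iint h(x)h(y)\big(f(x)-f(y)\big)^2p_t(x,y)\,\mu(dx)\mu(dy). \tag{3.3}$$

**Lemma 4.** *Multiplication by an admissible $h$ is a bijection of $\mathcal F$, and for $f\in\mathcal F$,*
$$\mathcal E(hf)-\int\frac{Lh}{h}\,(hf)^2\,d\mu=\mathcal E^h(f),\qquad \tfrac14\mathcal E(f)\le\mathcal E^h(f)\le4\,\mathcal E(f). \tag{3.4}$$

**Proof –** For $f\in L^2$, expanding the squares shows that $t^{-1}\langle hf,(1-P_t)hf\rangle$ equals the expression under the limit in (3.3) plus $t^{-1}\int f^2h\,(1-P_t)h\,d\mu$. The last term tends to $\int f^2h\,Lh\,d\mu$. The expression in (3.3) lies between $1/4$ and $4$ times $t^{-1}\langle f,(1-P_t)f\rangle$. Let $t\to0$. ▷

Thus $P^h_t:=h^{-1}e^{-t(L-Lh/h)}h$ is the conservative symmetric Markov semigroup on $L^2(h^2\mu)$ with form $\mathcal E^h$. Under (A2), the Leibniz rule gives $\mathcal E^h(f)=\int h^2\,d\Gamma(f)$, for the quasi-continuous version of $h$. We write $P^{h,D}_t$ for the killed semigroup and $\mathbf P^h_x$ for the law of the process.

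**Lemma 5.** *The following hold uniformly in admissible $h$.*

*(a) $\|P_t^h\|_{p\to\infty}\le C(1+t^{-\nu/2p})$ for $p\ge1$.*

*(b) Under (A2), for $r\ge1/4$, the exit time $\tau$ from $B(x,r)$ satisfies $\mathbf P^h_x(\tau\le t)\le Ce^{Ct-cr^2/t}$.*

*(c) Each ball $B(x,R)$ is covered by at most $C\mu(B(x,R+1))$ unit balls.*

**Proof –** By (3.4), the form $\mathcal E^h$ satisfies (3.1) uniformly in $h$. This gives (a), and also (3.2) for $P^h_t$ under (A2).

Integrating (3.2) over annuli with the volume bound gives $\mathbf P^h_y(d(y,X_s)\ge r/2)\le Ce^{Ct-cr^2/t}$ for $s\le t$. Since the process is conservative, the strong Markov property at $\tau$ gives (b).

By (b), $P_t1_{B(x,1/2)}\ge1/2$ on $B(x,1/4)$ for a fixed small $t$. Hence $\mu(B(x,1/2))\ge c$ by (1.3). A maximal $1$-separated set gives (c). ▷

For $\lambda\ge1$ and bounded $q\ge0$, define
$$G_\lambda[h,q]:=\Big(L-\frac{Lh}h+\frac\lambda h+q\Big)^{-1}.$$
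Let $G^D_\lambda[h]$ be the same operator with $L_D$ in place of $L$ and $q=0$. The kernel of either operator $G$ is nonnegative and at most that of $4\int_0^\infty e^{-\lambda t/2}P_t^h\,dt$. Since $\nu<4$, we get for $p\ge2$, with $C$ independent of $p$,
$$\|G\|_{p\to p}\le C\lambda^{-1},\qquad \|G\|_{p\to\infty}\le C\lambda^{-1+\nu/2p}. \tag{3.5}$$
In particular, $\|G\|_{\infty,2}\le C\lambda^{-\kappa}$.

These operators are nearly local. Let $D=B(x_0,r+1)$ and $x\in B(x_0,r)$. By Lemma 5, the kernel of $P_t^h-P_t^{h,D}$ at $x$ has $L^1$ norm at most $Ce^{-c/t}$ and $L^2$ norm at most $C(1+t^{-\nu/4})e^{-c/t}$. Integrating in $t$, we find for $j=1,2$ that
$$\begin{aligned}
\big\|1_{D^c}\,G_\lambda[h,q](x,\cdot)\big\|_j&\le Ce^{-c\sqrt\lambda},\\
\big\|(G_\lambda[h,q]-G_\lambda^D[h])(x,\cdot)\big\|_j&\le Ce^{-c\sqrt\lambda}\quad\text{if }q=0\text{ on }D.
\end{aligned} \tag{3.6}$$

### 3.3. Dependence on the ground state

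We need Lipschitz dependence on $h$ in $L^p$ for large $p$. In the absence of gradient estimates, we obtain it by complex interpolation, in the manner of Stein [St].

**Proposition 6.** *Let $D$ be a domain, let $h,\tilde h$ be admissible, and set $\delta=\|h-\tilde h\|_{L^\infty(D)}$ and $\Delta G=G_\lambda^D[h]-G_\lambda^D[\tilde h]$. Then $\|\Delta G\|_{2\to2}\le C\delta/\lambda$, and for $2\le p<\infty$,*
$$\lambda\|\Delta G\|_{\infty\to p}+\lambda^\kappa\|\Delta G\|_{p,2}+\sup_{t>0}\big\|P_t^{h,D}-P_t^{\tilde h,D}\big\|_{\infty\to p}\le C_p\,\mu(D)^{1/p}\delta .$$

**Proof – Step 1.** Let $\bar\mu$ be the normalised measure on $D$, and let $\mathcal H$ be a separable Hilbert space. Let $F$ be holomorphic from the unit disc to $L^2(\bar\mu;\mathcal H)$. Suppose that $F$ is bounded by $1$, and that $\|F(z)\|_\infty\le1$ for real $z$. We claim that
$$\|F(z)-F(0)\|_{L^p(\bar\mu;\mathcal H)}\le C_p|z|\qquad(-1<z<1). \tag{3.7}$$

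Write $F(z)=\sum a_kz^k$ and $\Phi(x)=1+\sum2^{-k}|a_k(x)|$. Then $\|\Phi\|_{L^2(\bar\mu)}\le3$. For almost every $x$, the function $F(\cdot)(x)$ is holomorphic on $|z|<1/2$, bounded there by $\Phi(x)$, and bounded by $1$ on the real diameter.

The two-constants theorem on the upper and lower half-discs gives $|F(z)(x)|\le\Phi(x)^{C|z|}$. So $|F(z)(x)|\le\Phi(x)^{2/p}$ on a disc of radius $c/p$. Cauchy's estimate gives (3.7) for $|z|\le c/2p$. For larger real $z$ it is trivial.

**Step 2.** We may assume $0<160\delta<1$. For $|z|<1$, put $\sigma=z/(160\delta)$, and define on $\mathcal F_D$ and on $D$
$$\mathcal E_z=(1-\sigma)\mathcal E^h+\sigma\mathcal E^{\tilde h},\qquad m_z=(1-\sigma)h^2+\sigma\tilde h^2,\qquad k_z=(1-\sigma)h+\sigma\tilde h .$$
Each differs from its value at $z=0$ by at most $|z|/10$ times that value. For $\mathcal E_z$ this follows from (3.3) under (A1), and from the energy measure formula under (A2).

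Let $J_z$ be the inverse, on $L^2(D,\mu)$, of the operator with form $\mathcal E_z+\lambda\langle k_z\cdot,\cdot\rangle$. Let $T_z(t)$ be the semigroup with form $\mathcal E_z$ and mass $m_z\mu$. Then $G^D_\lambda[h]=hJ_0h$ and $P^{h,D}_t=T_0(t)$. The value $z=160\delta$ corresponds in the same way to $\tilde h$.

For real $z$, the weights defining $\mathcal E_z$ are positive, so it is a Dirichlet form, and $\mathcal E_z\ge\mathcal E/5$. As in (3.5),
$$\|T_z(t)\|_{\infty\to\infty}\le1,\qquad\|J_z\|_{\infty\to\infty}\le C/\lambda,\qquad\|J_z\|_{\infty,2}\le C\lambda^{-\kappa}.$$

For complex $z$ we have $J_z=J_0^{1/2}(1+zY)^{-1}J_0^{1/2}$ with $\|Y\|\le1/10$. This gives $\|J_z\|_{2\to2}\le C/\lambda$ and $\|J_z-J_0\|_{2\to2}\le C|z|/\lambda$. Hölder's inequality for Schatten norms gives
$$\|J_z\|_{2,2}\le2\|J_0\|_{2,2}\le C\mu(D)^{1/2}\lambda^{-\kappa}.$$
Finally, for $|\arg\omega|\le2\pi/3$,
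$$\big|\mathcal E_z(f)+\omega\langle m_zf,f\rangle\big|\ge\tfrac25\big(\mathcal E_0(f)+|\omega|\langle m_0f,f\rangle\big).$$
The Lax–Milgram lemma and the contour formula for semigroups then show that $T_z(t)$ is holomorphic in $z$ and bounded on $L^2$, uniformly in $z$ and $t$.

Apply (3.7) to constant multiples of $\lambda J_zf$, $\lambda^\kappa J_z(x,\cdot)$ and $T_z(t)f$, where $\|f\|_\infty\le1$. Replacing the outer factors $h$ by $\tilde h$ costs terms of the same size. ▷

### 3.4. Regular potentials

Let $\Lambda\ge1$ and $0<a<1$. A bounded potential $V$ on a domain $D$ is *$(\Lambda,a)$-regular* if, for every $\lambda_n\ge\Lambda$, there is an admissible $h$ with
$$\|h-1\|_{L^\infty(D)}+\lambda_n^{-1}\|V-Lh/h\|_{L^\infty(D)}\le C_0(\Lambda/\lambda_n)^a .$$
The constants below may depend on $a$ and $C_0$, but not on $\|V\|_\infty$.

**Proposition 7.** *Let $V$ be $(\Lambda,a)$-regular, and set $S_t=e^{-t(L_D-V)}$. Then $L_D-V\ge-C\Lambda$ and $\|S_t\|_{q\to q}\le Ce^{C\Lambda t}$ for all $q$. If $p\ge2$, $\nu/2p<a$ and $s\le1/\Lambda$, then*
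$$\|S_s-P_s^D\|_{\infty\to\infty}\le C_p\,\mu(D)^{1/p}s^{-\nu/2p}(s\Lambda)^a .$$

**Proof –** The semigroup $h^{-1}S_th$ is $P_t^{h,D}$ perturbed by the potential $V-Lh/h$. Taking $\lambda_n\in[\Lambda,2\Lambda)$ gives the first two claims.

Taking $\lambda_n\in[1/s,2/s)$ gives $\|S_s-P_s^{h,D}\|_{\infty\to\infty}\le C(s\Lambda)^a$. Proposition 6 with $\tilde h=1$ then yields
$$\|S_s-P_s^D\|_{\infty\to p}\le C_p\mu(D)^{1/p}(s\Lambda)^a .$$
Put $s_j=2^{-j}s$. Iterating $S_{2t}-P^D_{2t}=P^D_t(S_t-P^D_t)+(S_t-P^D_t)S_t$ gives
$$S_s-P^D_s=\sum_{j\ge1}P^D_{s_j}\,(S_{s_j}-P^D_{s_j})\,S_{s-2s_j}.$$
The remainder in this iteration tends to zero because $V$ is bounded. Use $\|P^D_{s_j}\|_{p\to\infty}\le Cs_j^{-\nu/2p}$ and sum. ▷

## 4. A flow of counterterms

### 4.1. The equation with a barrier

Fix a nondecreasing $C^1$ function $\gamma$ on $(1/2,2)$ that vanishes on $[3/4,5/4]$ and tends to $-\infty$ and $+\infty$ at the endpoints. For $\lambda\ge1$ and $V\in L^\infty$, consider
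$$\frac{Lh}h+\lambda\Big(1-\frac1h\Big)+\gamma(h)=V. \tag{4.1}$$
Where $\gamma(h)=0$, this reads $(L-V+\lambda)h=\lambda$.

**Lemma 8.** *Equation (4.1) has a unique admissible solution $h=W_\lambda(V)$ with values in a compact subinterval of $(1/2,2)$. If $\tilde h=W_\lambda(\tilde V)$, then*
$$\tilde h-h=G_\lambda[h,q]\big((\tilde V-V)\tilde h\big),\qquad q:=\tilde h\int_0^1\gamma'\big(h+\sigma(\tilde h-h)\big)\,d\sigma\ \ge0. \tag{4.2}$$
*The map $W_\lambda$ is differentiable on $L^\infty$, with derivative $\psi\mapsto G_\lambda[h,h\gamma'(h)](h\psi)$.*

**Proof –** Write (4.1) as $Lh=F(h)$, where $F(h)=(V-\lambda-\gamma(h))h+\lambda$. Constants $h_-$ and $h_+$ close enough to $1/2$ and $2$ satisfy $F(h_-)\ge0\ge F(h_+)$. For large $\omega$, the map $h\mapsto(L+\omega)^{-1}(F(h)+\omega h)$ is monotone and preserves $[h_-,h_+]$. Its iterates from $h_-$ increase to a solution.

For any two solutions, (4.1) gives
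$$\Big(L-\frac{Lh}h+\frac\lambda h\Big)(\tilde h-h)=(\tilde V-V)\tilde h-\big(\gamma(\tilde h)-\gamma(h)\big)\tilde h .$$
This is (4.2). With (3.5), it implies uniqueness and Lipschitz continuity in $L^\infty$. Letting $\tilde V\to V$ gives the derivative. ▷

### 4.2. The flow and its a priori bound

We first truncate the noise. For integers $R\ge1$, set
$$v(R):=\log\big(e+R^2\mu(B_{R+1})\big).$$
For fixed $\varepsilon$, the suprema of $|\xi^\varepsilon|$ on unit balls have uniform Gaussian tails. By Lemma 5(c) and the Borel–Cantelli lemma, $\|\xi^\varepsilon\|_{L^\infty(B_R)}=O(v(R)^{1/2})$ almost surely. Since $v(R)\to\infty$ and $\kappa<1$, this is $o(v(R)^{1/2\kappa})$.

Let $\theta$ be a smooth odd function with $0\le\theta'\le1$, $|\theta|\le2K$, bounded second derivative, and $\theta(y)=y$ for $|y|\le K$. Put $\zeta=\theta(\xi^\varepsilon)$. We choose $K=K_\varepsilon\ge1/\varepsilon$ so large that
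$$\begin{aligned}
&\sup_x\mathbb P\big(\|\xi^\varepsilon\|_{L^\infty(B(x,3))}>K\big)\le\varepsilon,\\
&\mathbb P\big(\exists R:\ \|\xi^\varepsilon-\zeta\|_{L^\infty(B_R)}>v(R)^{1/2\kappa}\big)\le\varepsilon .
\end{aligned} \tag{4.3}$$

Choose $N=N_\varepsilon$ with $\lambda_N^{\nu/4}\ge K$. For $n\ge N$, set $b_n=0$ and $V_n=\zeta$. Then define, by downward induction,
$$h_n=W_{\lambda_n}(V_n),\qquad\phi_n=1-\frac1{h_n},\qquad\text{and, for }n<N,\quad b_n=\lambda_n\mathbb E\phi_{n+1},\quad V_n=V_{n+1}-b_n .$$
The $b_n$ are deterministic bounded functions.

Put $g_n=\phi_n-\mathbb E\phi_n$, so that $|g_n|\le2$. Since $\lambda_{n+1}=2\lambda_n$, the equation for $h_{n+1}$ says that $h_{n+1}=W_{\lambda_n}(V_n-\lambda_ng_{n+1})$ for $n<N$. Lemma 8 gives
$$h_n-h_{n+1}=\lambda_nG_{\lambda_n}[h_n,q_n]\,(g_{n+1}h_{n+1}),\qquad n<N. \tag{4.4}$$
Here $q_n\ge0$, and $q_n$ vanishes wherever both $h_n$ and $h_{n+1}$ lie in $[3/4,5/4]$. Only the centred quantity $g_{n+1}$ drives the increment.

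**Proposition 9.** *For $p\ge p_0:=\max(2,\nu/\kappa)$ and every unit ball $B$,*
$$\big\|\,\|h_n-1\|_{L^\infty(B)}\big\|_{L^p(\Omega)}\le C\sqrt p\;\lambda_n^{-\kappa+\nu/2p},$$
*with $C$ independent of $p$, $B$ and the regularisation. Consequently $\|b_n\|_\infty\le C_a\lambda_n^{1-a}$ for every $a<\kappa$.*

**Proof –** We use the Maurey–Pisier inequality [Pi]. For a functional $F$ of white noise that is Lipschitz along $L^2$, with Malliavin derivative $\mathsf DF$,
$$\|F-\mathbb EF\|_{L^p(\Omega)}\le C\sqrt p\,\big\|\,\|\mathsf DF\|_2\big\|_{L^p(\Omega)}\qquad(p\ge2). \tag{4.5}$$
By Lemma 8,
$$\mathsf D\phi_n(x)=A_\varepsilon\big(\theta'(\xi^\varepsilon)\,\mathcal K_n(x,\cdot)\big),\qquad\mathcal K_n:=h_n^{-2}\,G_{\lambda_n}[h_n,h_n\gamma'(h_n)]\,h_n . \tag{4.6}$$
By (3.5), its $L^2$ norm is at most $C\lambda_n^{-\kappa}$ for *every* realisation. Hence
$$\|g_n(x)\|_{L^p(\Omega)}\le C\sqrt p\,\lambda_n^{-\kappa}.$$
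To avoid point evaluations, one may apply (4.5) to the averages of $\phi_n$ over refining partitions of $M$ and pass to the limit. The same remark applies below.

Let $D$ be the ball of radius $2$ concentric with $B$. From (4.4), (3.5) and (3.6),
$$\|h_k-h_{k+1}\|_{L^\infty(B)}\le C\lambda_k^{\nu/2p}\|g_{k+1}\|_{L^p(D)}+Ce^{-c\sqrt{\lambda_k}}\qquad(k<N).$$
As $\mu(D)\le C$, the $L^p(\Omega)$ norm of the right side is at most $C\sqrt p\,\lambda_k^{-\kappa+\nu/2p}$.

For $k\ge N$, comparison with $W_\lambda(0)=1$ gives $\|h_k-1\|_\infty\le CK/\lambda_k\le C\lambda_k^{-\kappa}$. Summing over $k\ge n$ proves the first bound. The second follows by taking $p$ large. ▷

### 4.3. Removing the regularisation

Consider two regularisations, possibly the same, with parameters $\varepsilon$ and $\tilde\varepsilon$. Tildes mark the objects built from the second. For a random function $F$ depending on both parameters, set
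$$[F]_{p,q}:=\limsup_{\varepsilon,\tilde\varepsilon\to0}\ \sup_{x_0}\ \big\|\,\|F\|_{L^q(B(x_0,1))}\big\|_{L^p(\Omega)} .$$
By Lemma 5(c), any other fixed radius gives an equivalent quantity.

**Proposition 10.** *For all finite $a$ and $p$, we have $[h_n-\tilde h_n]_{p,\infty}\le C_{a,p}\lambda_n^{-a}$. The constant does not depend on the regularisations.*

**Proof –** Write $F_n\prec\lambda_n^{-a}$ if $[F_n]_{p,\infty}\le C_{p,a'}\lambda_n^{-a'}$ for all finite $p$ and all $a'<a$. Write $F_n\prec_*\lambda_n^{-a}$ if the same holds for $[F_n]_{p,p}$.

By Proposition 9, the functions $h_n-1$, $g_n$ and $h_n-\tilde h_n$ are all $\prec\lambda_n^{-\kappa}$. It therefore suffices to prove
$$h_n-\tilde h_n\prec\lambda_n^{-a}\quad\Longrightarrow\quad h_n-\tilde h_n\prec\lambda_n^{-a-\kappa}. \tag{4.7}$$

Fix $x_0$, and put $B=B(x_0,1)$, $D=B(x_0,2)$ and $D'=B(x_0,3)$. Let $E_n$ be the event that on $D'$, for both regularisations,
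$$|\xi^\varepsilon|\le K_\varepsilon\qquad\text{and}\qquad|h_m-1|\le\tfrac14(\lambda_n/\lambda_m)^{\kappa/2}\quad\text{for all }m\ge n .$$
Proposition 9 and (4.3) give $\mathbb P(E_n^c)\le C_j\lambda_n^{-j}+\varepsilon+\tilde\varepsilon$ for every $j$. The functions $h_n$, $g_n$ and $\|\mathsf D\phi_n(x)\|_2$ are deterministically bounded. So $E_n^c$ contributes negligibly to their moments, as do all errors of size $e^{-c\sqrt{\lambda_n}}$.

**Step 1: regularity of $h_n$.** On $E_n$ the barrier is inactive in $D'$ at all scales $m\ge n$. Therefore, on $D'$,
$$\frac{Lh_n}{h_n}-\frac{Lh_m}{h_m}=\lambda_m\phi_m-\lambda_n\phi_n-\sum_{n\le k<m}b_k .$$
Thus $V=Lh_n/h_n$ is $(\lambda_n,\kappa/2)$-regular on $D'$. Its killed semigroup satisfies $S_sh_n=h_nP_s^{h_n,D'}1$, which equals $h_n+O(e^{-c/s})$ on $D$. Likewise $P_s^{D'}h_n=P_sh_n+O(e^{-c/s})$ on $D$. Proposition 7 now gives, on $E_n$,
$$\|h_n-P_sh_n\|_{L^\infty(D)}\le C\lambda_n^{\kappa/2}s^{\kappa/4}\qquad(s\le1/\lambda_n). \tag{4.8}$$

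**Step 2: the fluctuations.** Put $\mathcal K_n^D=h_n^{-2}G^D_{\lambda_n}[h_n]h_n$. On $E_n$, (3.6) and (4.6) give
$$\|\mathsf D\phi_n(x)-A_\varepsilon\mathcal K^D_n(x,\cdot)\|_2\le Ce^{-c\sqrt{\lambda_n}}\qquad(x\in B).$$
We claim that, for fixed $n$, the norm $\|(1-A_\varepsilon)\mathcal K_n^D(x,\cdot)\|_2$ tends to zero as $\varepsilon\to0$, uniformly in $x$, $x_0$ and the realisation in $E_n$.

With the notation of Proposition 6, $\mathcal K^D_n(x,y)=h_n(x)^{-1}J_0(x,y)h_n(y)^2$. Write $J_0=\int_0^\infty e^{-t\mathcal A}dt$, where $\mathcal A=J_0^{-1}$. We make two replacements depending on a small $s$.

- Replace $J_0(x,\cdot)$ by $\int_s^\infty e^{-t\mathcal A}(x,\cdot)\,dt$. The $L^2$ error is $O(s^\kappa)$. By the spectral theorem, the new function has $\mathcal F$-norm at most $C_s$.
- Replace $h_n(y)$ by $F(y)$, where $F=s^{-1}\int_0^sP_th_n\,dt$. By (4.8), the error on $D$ tends uniformly to zero with $s$. The function $F$ is admissible and $|LF|\le2/s$. By (3.4), multiplication by $F$ has norm at most $C_s$ on $\mathcal F$.

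So $\mathcal K_n^D(x,\cdot)$ is uniformly approximable in $L^2$ by bounded subsets of $\mathcal F$. On such sets $1-A_\varepsilon$ tends uniformly to zero, which proves the claim.

Proposition 6 gives
$$\|\mathcal K^D_n-\tilde{\mathcal K}^D_n\|_{p,2}\le C_p\lambda_n^{-\kappa}\|h_n-\tilde h_n\|_{L^\infty(D)}.$$
Apply (4.5) to $\phi_n(x)-\tilde\phi_n(x)$ and integrate the $p$-th power over $B$. Under the hypothesis of (4.7), we obtain
$$g_n-\tilde g_n\prec_*\lambda_n^{-a-\kappa}. \tag{4.9}$$

**Step 3: the recursion.** For fixed $n$, (4.4) holds for both regularisations once the parameters are small. On $E_n$ we have $q_n=\tilde q_n=0$ on $D$. By (3.6), (3.5) and Proposition 6, the $L^p(B)$ norm of $(h_n-h_{n+1})-(\tilde h_n-\tilde h_{n+1})$ is then at most
$$\begin{aligned}
C_p\Big(&\|h_n-\tilde h_n\|_{L^\infty(D)}\|g_{n+1}\|_{L^\infty(D)}+\|g_{n+1}-\tilde g_{n+1}\|_{L^p(D)}\\
&+\|\tilde g_{n+1}\|_{L^\infty(D)}\|h_{n+1}-\tilde h_{n+1}\|_{L^\infty(D)}+e^{-c\sqrt{\lambda_n}}\Big).
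\end{aligned}$$
By Hölder's inequality and (4.9), this difference of increments is $\prec_*\lambda_n^{-a-\kappa}$. Sum the increments from $n$ to $m$, and let $m\to\infty$ using $[h_m-\tilde h_m]_{p,p}\to0$. This gives $h_n-\tilde h_n\prec_*\lambda_n^{-a-\kappa}$.

**Step 4: back to the supremum norm.** On $E_n$, (4.8) and Lemma 5 give, for $s\le1/\lambda_n$,
$$\|h_n-\tilde h_n\|_{L^\infty(B)}\le Cs^{-\nu/2p}\|h_n-\tilde h_n\|_{L^p(D)}+C\lambda_n^{\kappa/2}s^{\kappa/4}.$$
Take $s=\lambda_n^{-j}$, with $j$ so large that the last term is $O(\lambda_n^{-a-\kappa})$. Then take $p$ arbitrarily large. This proves (4.7). ▷

## 5. The Anderson operator and the (PAM) equation

### 5.1. The counterterms

Proposition 10 gives a constant $C_1$ such that, for any two regularisations,
$$\limsup_{\varepsilon,\tilde\varepsilon\to0}\|b_k^\varepsilon-\tilde b_k^{\tilde\varepsilon}\|_\infty\le C_1\lambda_k^{-1}.$$
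Fix once and for all $\bar b_k:=b_k^{\varepsilon_k}$, computed with the heat regularisation. We take $\varepsilon_k$ so small that, for this regularisation, $\|b_k^\varepsilon-\bar b_k\|_\infty\le2C_1\lambda_k^{-1}$ whenever $\varepsilon\le\varepsilon_k$.

For an arbitrary regularisation, let $m_\varepsilon$ be the largest $m\le N_\varepsilon$ such that $\|b^\varepsilon_k-\bar b_k\|_\infty\le4C_1\lambda_k^{-1}$ for all $k<m$. Then $m_\varepsilon\to\infty$. We define
$$c^\varepsilon:=\sum_{k<m_\varepsilon}\bar b_k+\sum_{k\ge m_\varepsilon}b_k^\varepsilon .$$
By uniqueness in Lemma 8, this construction respects the symmetries in Theorem 1. For every $n$,
$$\zeta-c^\varepsilon=V_n-\beta_n,\qquad\beta_n:=\sum_{k<n}b_k^\varepsilon+\sum_{k<m_\varepsilon}(\bar b_k-b_k^\varepsilon).$$
When $n\le m_\varepsilon$, we have $\beta_n=\sum_{k<n}\bar b_k+O(\lambda_n^{-1})$. Hence
$$\|\beta_n\|_\infty\le C_a\lambda_n^{1-a}\quad(a<\kappa),\qquad\limsup_{\varepsilon,\tilde\varepsilon\to0}\|\beta_n-\tilde\beta_n\|_\infty\le C\lambda_n^{-1}. \tag{5.1}$$

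**Lemma 11.** *For $z\ge p_0$, set $\Lambda_R=C_2\,(z+v(R))^{1/2\kappa}$, with $C_2$ a large constant. There is an event $\Omega_z^\varepsilon$ of probability at least $1-Ce^{-z}-\varepsilon$ on which the following hold for all integers $R\ge1$.*

- *$|h_n-1|\le1/4$ on $B_R$ whenever $\lambda_n\ge\Lambda_R$.*
- *$\xi^\varepsilon-c^\varepsilon$ is $(\Lambda_R,a)$-regular on $B_R$ for every $a<\kappa$, with $C_0$ depending only on $a$.*

**Proof –** Apply Proposition 9 with $p=z+n+v(R)$, for which $\lambda_n^{\nu/2p}\le C$. By Markov's inequality,
$$|h_n-1|\le C\lambda_n^{-\kappa}\sqrt{z+n+v(R)}$$
on any given unit ball, outside an event of probability $e^{-p}$. Sum these probabilities over the unit balls covering $B_R$, and then over $n$ and $R$. The total is at most $Ce^{-z}$. We also discard the second event in (4.3).

For $\lambda_n\ge\Lambda_R$, the displayed bound is at most $1/4$ and at most $C_a(\Lambda_R/\lambda_n)^a$. So $\gamma(h_n)=0$ on $B_R$, and there
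$$\xi^\varepsilon-c^\varepsilon-\frac{Lh_n}{h_n}=\lambda_n\phi_n-\beta_n+(\xi^\varepsilon-\zeta). \tag{5.2}$$
By (5.1) and (4.3), this is $O\big(\lambda_n(\Lambda_R/\lambda_n)^a\big)$. ▷

### 5.2. The operator

**Proof of Theorem 1 –** Fix $D\subset B_R$ and $z$. We work on $\Omega_z^\varepsilon\cap\Omega_z^{\tilde\varepsilon}$, and on the event that neither noise is truncated in $B_R$. The probability of the latter tends to one.

By Proposition 7, there is $\Lambda'=C\Lambda_R$ such that $X:=L_D-\xi^\varepsilon+c^\varepsilon+\Lambda'\ge1$. For $\lambda_n\ge\Lambda'$, equation (4.1) gives
$$X=G^{-1}+Q,\qquad G=G^D_{\lambda_n}[h_n],\qquad Q=\beta_n+\Lambda'-\lambda_n,\qquad\|Q\|_\infty\le C\lambda_n .$$
We have the algebraic identity
$$X^{-1}-\tilde X^{-1}=(1-X^{-1}Q)(G-\tilde G)(1-\tilde Q\tilde X^{-1})+X^{-1}(\tilde Q-Q)\tilde X^{-1}.$$
With Proposition 6, it gives
$$\|X^{-1}-\tilde X^{-1}\|_{2\to2}\le C\lambda_n\|h_n-\tilde h_n\|_{L^\infty(D)}+\|\beta_n-\tilde\beta_n\|_\infty .$$
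By Proposition 10 and (5.1), the upper limit of the expectation of the right side is at most $C_D\lambda_n^{-1}$. As $n$ is arbitrary, the left side tends to zero in probability on our event. By the functional calculus, the two semigroups $S_t$ and $\tilde S_t$ satisfy $\sup_{s\le t\le T}\|S_t-\tilde S_t\|_{2\to2}\to0$ there, for each $s>0$.

Proposition 7 gives $\|S_t-P^D_t\|_{\infty\to\infty}\le Ct^{\kappa/2}$ for small $t$, with $C$ depending on $z$ and $D$. This controls $S_t-\tilde S_t$ for $t\le2s$. For $2s\le t\le T$, write $S_t=S_sS_{t-s}$ and replace $S_s$ by $P_s^D$. We get
$$\|S_t-\tilde S_t\|_{\infty\to\infty}\le Cs^{\kappa/2}+Cs^{-\nu/4}\|S_{t-s}-\tilde S_{t-s}\|_{2\to2}.$$
Let $\varepsilon,\tilde\varepsilon\to0$, then $s\to0$, and then $z\to\infty$. The semigroups are Cauchy in probability in the $L^\infty$ operator norm, uniformly on $[0,T]$. By symmetry and interpolation, the same holds for every $q$. Since the two regularisations were arbitrary, the limit does not depend on the choice.

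The limit is a self-adjoint semigroup, compact for $t>0$. It is strongly continuous because its distance to $P^D_t$ tends to zero with $t$. Let $-H_D$ be its generator.

On $\Omega^\varepsilon_z$ the regularised operators are bounded below by $-C(z+v(R))^{1/2\kappa}$. This gives the tail bound, since $2\kappa=2-\nu/2$.

Finally, with the heat regularisation, replacing $\xi$ by $\xi+\psi$ subtracts $P_\varepsilon\psi$ from the operator. As a multiplication operator, $P_\varepsilon\psi$ converges strongly to $\psi$. Convergence in probability is preserved by Cameron–Martin shifts, so $H_D(\xi+\psi)=H_D(\xi)-\psi$. ▷

### 5.3. The equation

**Proof of Theorem 2 –** Let
$$S_tf(x)=\mathbf E_x\Big[e^{\int_0^t(\xi^\varepsilon-c^\varepsilon)(X_r)\,dr}f(X_t)\Big],$$
so that $u^\varepsilon(t)=S_tu_0$. Under (A1), this is the semigroup of Theorem 1, and the exit terms below are absent. We work on $\Omega_z^\varepsilon$, with $t\le T$.

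**(a)** Let $\tau_R$ be the exit time from $B_R$. Let $x\in B_R$ and $|f|\le e^{l\langle\cdot\rangle}$. Split the expectation according to the events $\{t<\tau_{R+1}\}$, labelled $k=0$, and $\{\tau_{R+k}\le t<\tau_{R+k+1}\}$ for $k\ge1$.

On the $k$-th event, use the ground state transform by $h_n$, with $\lambda_n\in[\Lambda_{R+k+1},2\Lambda_{R+k+1})$. By Lemmas 11 and 5(b), the $k$-th term is at most
$$C\exp\Big(Ct\Lambda_{R+k+1}+l(R+k+2)-\frac{ck^2}t\Big). \tag{5.3}$$
The constants in the exponent do not depend on $z$ or $T$.

If $\log\mu(B_R)=o(R^{4-\nu})$, then $\Lambda_R=o(R^2)$. The series (5.3) then converges uniformly in $\varepsilon$ and $t\le T$. If $\log\mu(B_R)=O(R^{4-\nu})$, then $\Lambda_R\le C(z^{1/2\kappa}+R^2)$, and the same is true for a small $T$ independent of $z$.

The partial sums of the decomposition are solutions killed outside a ball, and these converge by Theorem 1. Letting $z\to\infty$ proves (a).

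**(b)** Constants may now depend on $z$ and $T$. Write $|f|_l=\|e^{-l\langle\cdot\rangle}f\|_\infty$ and $a=\alpha'/2<\kappa$. For $l\in[\ell,\ell+T]$ and $s\le1$, we claim that
$$|S_tf|_{l+t/2}\le C|f|_l,\qquad|(S_s-P_s)f|_{l+s/2}\le Cs^a|f|_l . \tag{5.4}$$

Take $|f|_l=1$ and $R=\lceil\langle x\rangle\rceil$. Polynomial growth gives $\Lambda_R\le C_\eta R^\eta$ for every $\eta>0$. So (5.3) bounds $S_t|f|(x)$ by $Ce^{(l+t/4)\langle x\rangle}$. The terms with $k\ge1$ carry an extra factor $e^{-c/t}$. The same bounds hold for $P_t$.

If $s\Lambda_{R+1}\le1$, apply Proposition 7 on $B_{R+1}$, with an exponent $a'\in(a,\kappa)$ and a large $p$. If $s\Lambda_{R+1}>1$, use the bounds just obtained and $1\le(s\Lambda_{R+1})^{a'}$. In both cases, for small $\eta>0$,
$$|(S_s-P_s)f(x)|\le Cs^a\,(s\langle x\rangle)^\eta\,e^{(l+s/4)\langle x\rangle}.$$
This proves (5.4).

The hypothesis on $u_0$ now gives $|S_su_0-u_0|_{\ell+s/2}\le Cs^a$. Hence
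$$|u^\varepsilon(t+s)-u^\varepsilon(t)|_{\ell+(t+s)/2}\le Cs^a . \tag{5.5}$$
For the spatial increments, use the decompositions
$$(1-P_s)u^\varepsilon(t)=\begin{cases}(S_s-P_s)u^\varepsilon(t)-\big(u^\varepsilon(t+s)-u^\varepsilon(t)\big),&s\le t,\\[2pt](1-P_s)\big(u^\varepsilon(t)-u_0\big)+(1-P_s)u_0,&s>t.\end{cases}$$
The estimates (5.4) and (5.5), used with horizon $T+1$, give $|(1-P_s)u^\varepsilon(t)|_{\ell+t}\le Cs^a$. Therefore $\|u^\varepsilon\|_{\alpha',w}\le C$.

They also give
$$\frac{|u^\varepsilon(t)-u_0|}{w_t}\le Ct^ae^{-t\langle x\rangle/2}\le C\langle x\rangle^{-a}.$$
Together with (a), this proves convergence in probability in the weighted supremum norm. We conclude by the interpolation inequality
$$\|u\|_{\alpha,w}\le C\|u/w\|_\infty^{1-\alpha/\alpha'}\|u\|_{\alpha',w}^{\alpha/\alpha'}.\qquad ▷$$

## 6. A look beyond the thresholds

### 6.1. The dimension

Lemma 4 did not use (1.3), so it is available in the setting of Theorem 3(a).

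**Lemma 12.** *In that setting, let $0<\delta\le1/5$ and $0<s\le1$. Suppose that, along a sequence $\varepsilon\to0$, the event $\{\sup_{t\le s}\|u^\varepsilon(t)-1\|_\infty\le\delta\}$ has probability at least $3/4$. Then, with a universal constant $C$,*
$$\|f\|_4^2\le C\delta\big(\mathcal E(f)+s^{-1}\|f\|_2^2\big)\qquad(f\in\mathcal F). \tag{6.1}$$

**Proof –** We may take $f$ bounded and nonzero. Put $\psi=f^2/\|f\|_4^2$, so that $\|\psi\|_2=1$. The laws of $\xi$ and $\xi+\psi$ are at total variation distance at most $(2\pi)^{-1/2}<1/2$. So there is a realisation for which the event holds for both $\xi$ and $\xi+\psi$.

Let $h$ and $\tilde h$ be the averages over $[0,s]$ of the two solutions. They take values in $[1-\delta,1+\delta]$. We have $(L-\xi^\varepsilon+c^\varepsilon)h=(1-u^\varepsilon(s))/s$, and likewise for $\tilde h$. Therefore
$$\frac{L\tilde h}{\tilde h}-\frac{Lh}h\ge P_\varepsilon\psi-\frac{4\delta}s .$$
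The counterterm has cancelled.

The function $k=\tilde h-(1-5\delta)h$ lies in $[3\delta,7\delta]$, so $k/4\delta$ is admissible. Since $P_\varepsilon\psi\ge0$,
$$\frac{Lk}k-\frac{Lh}h=\frac{\tilde h}k\Big(\frac{L\tilde h}{\tilde h}-\frac{Lh}h\Big)\ge\frac{P_\varepsilon\psi}{14\delta}-\frac Cs .$$
Applying (3.4) to $k/4\delta$ gives $\mathcal E(hf)\ge\int(Lk/k)(hf)^2d\mu$. Applying it to $h$ then gives
$$4\,\mathcal E(f)\ge\mathcal E^h(f)\ge\int\Big(\frac{P_\varepsilon\psi}{14\delta}-\frac Cs\Big)h^2f^2\,d\mu .$$
Use $1/4\le h^2\le4$ and let $\varepsilon\to0$. ▷

**Proof of Theorem 3(a) –** Tightness gives (6.1) with $\delta=Cs^a$ for all $s\le s_0$. Choose $s=s_0\|f\|_2^2/(\mathcal E(f)+\|f\|_2^2)$. We obtain
$$\|f\|_4^2\le C\big(\mathcal E(f)+\|f\|_2^2\big)^{1-a}\|f\|_2^{2a}.$$
Combined with $\|f\|_2^3\le\|f\|_1\|f\|_4^2$, this is the Nash inequality (3.1) with $\nu=4(1-a)$. Hence (1.3) holds.

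Now let $M$ be a closed manifold of dimension $n\ge4$, and suppose that $u^\varepsilon$ converges in law along a sequence. Then for every small $\delta$, the hypothesis of Lemma 12 holds for some $s$. Testing (6.1) on a bump function of radius $r$ gives
$$1\le C\delta\big(r^{n/2-2}+s^{-1}r^{n/2}\big).$$
Letting $r\to0$ gives $1\le C\delta$, which is false for small $\delta$. ▷

### 6.2. The volume growth

**Proof of Theorem 3(b) –** Volume comparison and the Li–Yau estimate give (A2) with $\nu=3$, and $\mu(B(x,r))\asymp r^3$ for $r\le1$. Along a sequence of integers $R\to\infty$, there are $m\ge e^{cR}$ disjoint unit balls $B(x_i,1)$ with centres in $B_R$. In what follows we let $\varepsilon\to0$ first and then $R\to\infty$. "With high probability" refers to this order.

**Step 1: a high peak.** Put $r=A/R$, with $A$ a large constant. Let $\psi_i$ be the $L^2$-normalised indicator of $B(x_i,r)$. The variables $Z_i=\xi(\psi_i)$ are independent standard Gaussians. Let $I$ be the index of the largest, and let $Z'$ be an independent standard Gaussian. With high probability, $Z_I-Z'\ge c\sqrt R$.

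Each $\xi^{(i)}=\xi+(Z'-Z_i)\psi_i$ is a white noise independent of $Z_i$. Call $i$ *good* if the potential (noise regularised, minus $c^\varepsilon$) built from $\xi^{(i)}$ equals $Lh/h+O(R)$ on $B(x_i,1)$ for some admissible $h$. Apply Proposition 9 and (5.2) with $\lambda_n\in[R,2R)$, together with (4.3). They show that each $i$ is good with high probability, uniformly in $i$.

The conditional probability $\mathbb P(I=i\mid\xi^{(i)})$ is the minimum of $m-1$ independent uniform variables, so its $L^2(\Omega)$ norm is at most $\sqrt2/m$. By the Cauchy–Schwarz inequality,
$$\mathbb P(I\text{ is not good})\le\sqrt2\,\max_i\mathbb P(i\text{ is not good})^{1/2}.$$
So $I$ is good with high probability.

Let $-E$ be the lowest Dirichlet eigenvalue of $L-\xi^\varepsilon+c^\varepsilon$ on $B(x_I,1)$, with eigenfunction $\varphi\ge0$ normalised by $\|\varphi\|_\infty=1$. Recall that $\xi=\xi^{(I)}+(Z_I-Z')\psi_I$. Test the operator on $h\cdot(r-d(x_I,\cdot))_+$ and use (3.4). For small $\varepsilon$,
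$$E\ge c\sqrt R\,r^{-3/2}-Cr^{-2}-CR=\big(cA^{-3/2}-CA^{-2}\big)R^2-CR .$$
Fixing $A$ large, we get $E\ge c_1R^2$ with high probability.

**Step 2: reaching the peak.** Lemma 11 with $z=R$ shows that, with high probability, $\xi^\varepsilon-c^\varepsilon=Lh/h+O(R^2)$ on $B_{R+2}$ for some admissible $h$. By Lemma 5(a), the semigroup killed outside $B(x_I,1)$ has $L^1\to L^\infty$ norm at most $e^{CR^2}$ at time $1$. Since $E\ge0$, it follows that $\|\varphi\|_1\ge e^{-CR^2}$.

By [SC], the parabolic Harnack inequality holds on balls of radius at most one for the measurable weight $h^2\in[1/4,4]$, with uniform constants. In particular, for small $s$, the kernel of $P^h_s$ killed outside $B(y,1)$ is at least $cs^{-3/2}$ on $B(y,c\sqrt s)\times B(y,c\sqrt s)$.

Chain this estimate $O(R^2)$ times along geodesics through $o$. The kernel of $P_1^{h,B_{R+2}}$ is then at least $e^{-CR^2}$ on $B_1\times B_{R+1}$. The Feynman–Kac semigroup $S_1$ satisfies the same lower bound, with a larger $C$.

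Since $S_{t-1}1\ge e^{E(t-1)}\varphi$, we conclude that with high probability, on $B_1$,
$$u^\varepsilon(t)\ge e^{E(t-1)}S_1\varphi\ge\exp\big((c_1(t-1)-C)R^2\big).$$
The theorem follows with $T^*=1+C/c_1$. ▷
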